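\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\rr}{\varrho}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}

\title[An essential spectral gap for twisted Laplacians]{An explicit essential spectral gap for twisted Laplacians on compact hyperbolic surfaces}
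\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\Gamma\backslash\Hy$ be a compact hyperbolic surface and let $\rr$ be any finite dimensional complex representation of $\Gamma$. Naud and Spilioti placed the spectrum of the twisted Laplacian $\Delta_\rr$ in a parabolic region indexed by a critical exponent $\delta$, and conjectured that a strictly smaller region contains all but finitely many eigenvalues. We prove this conjecture, and show that any index larger than $(\delta+\Lambda)/2$ will do, where $\Lambda<\delta$ is the maximal growth rate of $\rr$ along closed geodesics. This value is optimal for the Fuchsian representations. The proof rests on square root cancellation in weighted Fourier matrices built on an orbit of $\Gamma$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A representation of the fundamental group of a closed manifold defines a flat bundle, and with it a twisted Laplacian. For a unitary representation this operator is self-adjoint. On a hyperbolic surface, this is why the corresponding Selberg zeta function satisfies the Riemann hypothesis up to finitely many exceptions. Most representations of a surface group are not unitary, however. The eigenvalues then spread into the complex plane, and one would like to know how far they can go at high frequency. We give an explicit bound which holds for every representation.

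Let $\Gamma\subset G:=\mathrm{PSL}_2(\R)$ be discrete, torsion free and co-compact, let $X=\Gamma\backslash\Hy$, and let $\rr:\Gamma\to\mathrm{GL}(V)$ be a finite dimensional complex representation. The twisted Laplacian $\Delta_\rr$ is the positive hyperbolic Laplacian acting on functions $F:\Hy\to V$ such that $F(\gamma z)=\rr(\gamma)F(z)$ for all $\gamma\in\Gamma$. Its spectrum is discrete and obeys a Weyl law \cite{Muller}. We write the eigenvalues as $s(1-s)$ with $\Re s\geq1/2$, and set
$$\mathcal C_\sigma:=\{s(1-s)\ :\ 1/2\leq\Re s\leq\sigma\}.$$
Let $\mathcal P$ be the set of primitive conjugacy classes of $\Gamma$, let $\ell(\gamma)$ be the translation length of $\gamma$, and let $\mathrm{rad}$ denote the spectral radius. We will use two exponents:
$$\delta:=\inf\Big\{s>0 : \sum_{\gamma\in\mathcal P,\,k\geq1}|\tr\rr(\gamma^k)|e^{-sk\ell(\gamma)}<\infty\Big\},\qquad
\Lambda:=\sup_{\gamma\in\mathcal P}\frac{\log\mathrm{rad}(\rr(\gamma))}{\ell(\gamma)}.$$

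Naud and Spilioti \cite{NS} proved that $\Sp(\Delta_\rr)\subset\mathcal C_\delta$. For representations of Teichm\"uller type, they showed that the eigenvalues outside a smaller region have density zero, with a power saving. In \cite[\S7]{NS} they conjectured that there is always an \emph{essential spectral gap}, that is, $\Sp(\Delta_\rr)\setminus\mathcal C_{\delta-\epsilon}$ is finite for some $\epsilon>0$. Our main result proves this with an explicit gap.

\begin{thm}\label{main}
For every representation $\rr$ we have $0\leq\Lambda<\delta\leq\Lambda+1$. Set
$$\delta_1:=\frac{\delta+\Lambda}{2}<\delta.$$
Then for every $\sigma>\delta_1$ the set $\Sp(\Delta_\rr)\setminus\mathcal C_\sigma$ is finite.
\end{thm}

Equivalently, by \cite[Theorem 2.1]{NS}, the twisted Selberg zeta function has finitely many zeros in $\{\Re s>\sigma\}$. The representation need not be irreducible, discrete or Anosov. We will see in \S3 that $\delta_1$ is optimal for all the examples computed in \cite{NS}. We will also see that for real characters the gap $\delta-\delta_1$ is optimal up to a factor $4$.

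One consequence is a prime geodesic theorem whose error exponent is any number above $(3\delta+\Lambda)/4$. For the trivial representation this is the classical exponent $3/4$.

\begin{cor}
Assume that $\tr\rr(\gamma)\geq0$ for all $\gamma\in\Gamma$, and let $\delta_1<\sigma<\delta$. Let $s_1,\dots,s_n$ be the parameters of the eigenvalues outside $\mathcal C_\sigma$, repeated with algebraic multiplicity. Then, as $T\to+\infty$,
$$\sum_{\gamma\in\mathcal P,\ k\ell(\gamma)\leq T}\ell(\gamma)\tr\rr(\gamma^k)=\sum_{j=1}^n\frac{e^{s_jT}}{s_j}+O\big(e^{(\delta+\sigma)T/2}\big).$$
\end{cor}

\begin{proof}
For $g\in C_c^\infty(\R)$ even, set $H(s)=\int g(u)e^{(s-1/2)u}du$. M\"uller's trace formula \cite{Muller} says that the sum of $H(s)$ over all eigenvalues equals
$$\frac{\dim V\,\mathrm{Vol}(X)}{4\pi}\int_\R H(\tfrac12+ir)\,r\tanh(\pi r)\,dr+\sum_{\gamma\in\mathcal P,\,k\geq1}\frac{\ell(\gamma)\tr\rr(\gamma^k)}{2\sinh(k\ell(\gamma)/2)}\,g(k\ell(\gamma)).$$
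Take $g(u)=2\sinh(|u|/2)\chi(|u|)$. Here $0\leq\chi\leq1$ vanishes near $0$, equals $1$ from the systole up to $T$, and falls to $0$ on $[T,T+\epsilon]$, with $j$-th derivative $O(\epsilon^{-j})$ there.

Since $\delta-1<\sigma$, we have $H(s_j)=e^{s_jT}/s_j+O(\epsilon e^{\delta T}+e^{\sigma T})$. For $1/2\leq\Re s\leq\sigma$, integration by parts gives $H(s)=O(e^{\sigma T}|s|^{-1}(1+\epsilon|s|)^{-2})$. By the Weyl law, the remaining eigenvalues and the integral contribute $O(e^{\sigma T}/\epsilon)$. Choose $\epsilon=e^{(\sigma-\delta)T/2}$. By positivity of the traces, the sharp sum lies between the smoothed sums for $T-\epsilon$ and for $T$.
\end{proof}

The closest earlier results concern real characters, for which $\Delta_\rr$ is a damped wave operator \cite{Anantharaman}. In that case two high frequency bounds are classical. One is the pressure bound $\Re s\leq\delta$, see Schenck \cite{Schenck}. The other is the bound $\Re s\leq\frac12+\Lambda+o(1)$ of Lebeau \cite{Lebeau} and Sj\"ostrand \cite{Sjostrand}, which Klein \cite{Klein} extended to matrix dampings. Our $\delta_1$ is smaller than $\delta$, and it is smaller than $\frac12+\Lambda$ unless $\delta=1+\Lambda$. For scalar weights, the methods of Dolgopyat \cite{Dolgopyat} and of Bourgain--Dyatlov \cite{BD2} give gaps with no useful control of their size, see for example Jin \cite{Jin}. Lower bounds are due to Anantharaman \cite{Anantharaman} and Gong--Jin \cite{GJ}. The number $\delta_1$ is a weighted analogue of the value $\delta/2$ proposed by Jakobson and Naud \cite{JN} for convex co-compact surfaces. See \cite{BD1,CD} for gaps in that setting which depend only on $\delta$.

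We follow Dyatlov--Zahl \cite{DZahl} and Dyatlov--Zworski \cite{DZworski} in reducing the gap to an uncertainty principle. Here this means bounding the norm of a Fourier matrix weighted by $\|\rr(\gamma)\|$. We show that, up to an $\epsilon$ in the exponent, the bound valid for a single row also holds for the whole matrix.

To do so we factor the matrix into a chain of smaller ones, as in the fast Fourier transform \cite{CT}. A fourth moment estimate shows that, for most values of a dilation parameter, a segment of the chain has few large singular values. The neighbouring letters make this parameter random. Discarding the small singular values therefore lowers the Hilbert--Schmidt exponent of the chain by a fixed amount, and after boundedly many repetitions nothing is left.

The randomness comes from Bourgain's sum-product theorem \cite{Bourgain} and the nonlinearity of M\"obius maps, which we combine as Bourgain and Dyatlov do in \cite{BD1}. The idea of passing from typical parameters to all parameters through self-similarity is borrowed from Hochman--Shmerkin \cite{HS} and Shmerkin \cite{Shmerkin}.

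The paper is organized as follows. In \S2 we relate $\delta$ and $\Lambda$ to the norms $\|\rr(\gamma)\|$ and prove that $\Lambda<\delta$. Examples are given in \S3. In \S4 we code the action of $\Gamma$ on the boundary, state the uncertainty principle, and deduce Theorem \ref{main} from it. Chains of matrices are introduced in \S5, and the uncertainty principle is proved in \S6. The equidistribution estimate needed there is proved in the Appendix.

\section{The two exponents and the growth of norms}

Replacing $\rr$ by the direct sum of its irreducible constituents changes neither $\delta$ nor $\Lambda$. It also removes no point from the spectrum, because an eigenfunction either takes values in a given invariant subspace or projects to an eigenfunction of the quotient. \emph{From now on we assume that $\rr$ is semisimple.}

We fix a Hermitian norm on $V$, use the upper half-plane model, and write $|\gamma|=d(i,\gamma i)$. Since $\mathrm{rad}(A)\,\mathrm{rad}(A^{-1})\geq1$, we have $\Lambda\geq0$. The bound $|\tr\rr(\gamma)|\leq(\dim V)e^{\Lambda\ell(\gamma)}$ and the classical prime geodesic theorem give $\delta\leq\Lambda+1$.

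\begin{propo}\label{growth}
We have $\delta\geq1$, and for all $\epsilon>0$,
$$\|\rr(\gamma)\|\lesssim e^{\Lambda|\gamma|},\qquad\sum_{|\gamma|\leq R}\|\rr(\gamma)\|\lesssim_\epsilon e^{(\delta+\epsilon)R}.$$
\end{propo}

\begin{proof}
The span of $\rr(\Gamma)$ is a direct sum of full matrix algebras, so the form $\tr(AB)$ is nondegenerate on it. Hence there is a finite set $S\subset\Gamma$ such that $\|\rr(\gamma)\|\lesssim\sum_{g\in S}|\tr\rr(\gamma g)|$. Since $\ell(\gamma g)\leq|\gamma|+O(1)$, the first bound follows.

For $\gamma\neq1$ we have $\sinh(|\gamma|/2)=\cosh(d(i,\mathrm{axis}(\gamma)))\sinh(\ell(\gamma)/2)$. So if $|\gamma|\leq R$, the axis of $\gamma$ meets the ball of radius $(R-\ell(\gamma))/2+O(1)$ around $i$. Cutting the closed geodesic into unit arcs, we see that a conjugacy class of length $\ell\leq R$ has $O(\ell e^{(R-\ell)/2})$ such elements. For $s>\max(\delta,1/2)$ we obtain
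$$\sum_{|\gamma|\leq R}|\tr\rr(\gamma)|\lesssim1+Re^{R/2}\sum_{\gamma\in\mathcal P,\ k\ell(\gamma)\leq R}|\tr\rr(\gamma^k)|e^{-k\ell(\gamma)/2}\lesssim Re^{sR}.$$
The same bound then holds for the sum of the norms. That sum is $\gtrsim e^R$, because $\|\rr(\gamma)\|+\|\rr(\gamma^{-1})\|\geq2$. Thus $\delta\geq1$, and the second bound follows.
\end{proof}

\begin{propo}
We have $\Lambda<\delta$.
\end{propo}

\begin{proof}
Some irreducible constituent has the same exponent $\Lambda$. By Proposition \ref{growth}, it is therefore enough to show that for $\rr$ irreducible the series $\Sigma(s)=\sum_\gamma\|\rr(\gamma)\|e^{-s|\gamma|}$ diverges for some $s>\Lambda$. Assume that it converges for all $s>\Lambda$.

We first need a form of quasi-multiplicativity (compare \cite{Feng}). There is a finite set $S\subset\Gamma$ such that, for all $\gamma_1,\gamma_2\in\Gamma$, some $g\in S$ satisfies
\begin{equation}\label{quasi}
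\|\rr(\gamma_1g\gamma_2)\|\gtrsim\|\rr(\gamma_1)\|\,\|\rr(\gamma_2)\|,\qquad|\gamma_1g\gamma_2|\geq|\gamma_1|+|\gamma_2|-O(1).
\end{equation}
The norm of the $2\times2$ matrix $\gamma$ is $e^{|\gamma|/2}$, so both inequalities have the same form. By compactness it suffices to find, for nonzero $A_1,A_2\in\mathrm{End}(V)$ and nonzero real $2\times2$ matrices $B_1,B_2$, an element $g$ with $A_1\rr(g)A_2\neq0$ and $B_1gB_2\neq0$.

Irreducibility gives $g_0$ with $A_1\rr(g_0)A_2\neq0$. Choose a line in the image of $B_2$, and $k\in\Gamma$ which does not fix it. The images of this line under the powers of $k$ are distinct, so $B_1g_0k^nB_2\neq0$ for all large $n$. By the Cayley--Hamilton theorem, $A_1\rr(g_0k^n)A_2$ cannot vanish for all large $n$. This proves \eqref{quasi}.

For a large enough constant $r_0$, set $\mathcal K(\gamma)=\{\gamma' : |\gamma'|\geq|\gamma|+|\gamma^{-1}\gamma'|-r_0\}$. Summing \eqref{quasi} over $\gamma_2$ gives, uniformly for $\Lambda<s\leq\Lambda+1$,
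\begin{equation}\label{cone}
\sum_{\gamma'\in\mathcal K(\gamma)}\|\rr(\gamma')\|e^{-s|\gamma'|}\gtrsim\|\rr(\gamma)\|e^{-s|\gamma|}\,\Sigma(s).
\end{equation}

Next, there are arbitrarily long $\gamma$ with $\|\rr(\gamma)\|\gtrsim e^{\Lambda|\gamma|}$. Otherwise, for some large $R$, all elements of length $R+O(1)$ would have norm at most $\frac12e^{\Lambda R}$. Cutting powers $\gamma^n$ into such pieces, we would get $\Lambda\leq\Lambda-(\log2)/R$.

Take such a $\gamma$ and a large constant $L$. For $1\leq j\leq|\gamma|/L$, follow the segment $[i,\gamma i]$ for a distance $jL$, turn by a right angle, and go on for a distance $L$. Let $\gamma_ji$ be an orbit point nearest to the endpoint. Seen from $i$, the point $\gamma_ji$ makes an angle $\asymp e^{-jL}$ with the segment. The points of $\mathcal K(\gamma_j)i$ make an angle $O(e^{-(j+1)L})$ with $\gamma_ji$. So the sets $\mathcal K(\gamma_j)$ are disjoint once $L$ is large. By Proposition \ref{growth},
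$$\|\rr(\gamma_j)\|\geq\|\rr(\gamma)\|\,\|\rr(\gamma_j^{-1}\gamma)\|^{-1}\gtrsim_Le^{\Lambda|\gamma_j|}.$$
Sum \eqref{cone} over the $\gamma_j$, divide by $\Sigma(s)$, and let $s\to\Lambda$. This gives $|\gamma|=O(1)$, a contradiction.
\end{proof}

\section{Examples}

Let $\sigma_{\rm ess}$ be the infimum of the $\sigma>1/2$ for which $\Sp(\Delta_\rr)\setminus\mathcal C_\sigma$ is finite. Theorem \ref{main} says that $\sigma_{\rm ess}\leq\delta_1$.

\subsection{The Fuchsian representations}
Let $\rr$ be the $n$-th symmetric power of a lift of $\Gamma$ to $\mathrm{SL}_2(\R)$. Then $\Lambda=n/2$ and $\delta=1+n/2$. The computations of \cite[\S3]{NS} exhibit infinitely many eigenvalues with $\Re s=(n+1)/2$. Hence $\sigma_{\rm ess}=\delta_1$.

\subsection{Representations of Teichm\"uller type}
Here $|\tr\rr(\gamma)|\asymp e^{\beta\ell_\rho(\gamma)}$, where $\ell_\rho$ is the length function of a second hyperbolic structure. Thus $\Lambda=\beta I_+$ with $I_+=\sup_\gamma\ell_\rho(\gamma)/\ell(\gamma)$, and
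$$\delta_1=\frac\delta2+\frac\beta2I_+.$$
This is exactly the upper bound given in \cite[\S6.3]{NS} for the threshold $\delta_0$ of the density theorem. Beyond it, the power saving of \cite{NS} is replaced by finiteness.

\subsection{Real characters}
Let $\rr(\gamma)=\exp\int_\gamma\omega$, with $\omega$ a real harmonic form. Then $\delta$ is the pressure of $\omega$ and $\Lambda$ is its stable norm. Gong and Jin \cite{GJ} proved that $\sigma_{\rm ess}\geq2\Lambda-\delta$. Together with Theorem \ref{main}, this determines the gap up to a factor $4$, on every surface and for every $\omega$:
$$\tfrac12(\delta-\Lambda)\leq\delta-\sigma_{\rm ess}\leq2(\delta-\Lambda).$$

\section{Boundary coding and transfer operators}

\subsection{Alphabets}
Set $I=[-\frac12,\frac12]$ and consider the M\"obius maps
$$n_x(u)=u+x,\qquad d_R(u)=e^{-R}u,\qquad h_\zeta(u)=\frac{u}{1+\zeta u}.$$
Let $g^T$ denote the transpose of $g\in G$. If $g(0)\neq\infty$, a direct computation gives
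\begin{equation}\label{bruhat}
g(u)=x_g+\alpha_gh_{\zeta_g}(u),\qquad\text{where }x_g=g(0),\ \alpha_g=g'(0),\ \zeta_g=g^T(0).
\end{equation}
In particular $g'(u)=\alpha_g(1+\zeta_gu)^{-2}$. Transposition exchanges $x_g$ and $\zeta_g$, and preserves $\alpha_g$.

\begin{defi}
An \emph{alphabet at scale $q$}, with constant $K$, is a finite indexed family $\A$ of elements of $G$ such that:
\begin{enumerate}
\item $a(I)\subset I$, $a^T(I)\subset I$ and $K^{-1}\leq q\alpha_a\leq K$ for all $a\in\A$;
\item any interval of length $1/q$ contains $x_a$ for at most $K$ letters $a$, and contains $\zeta_a$ for at most $K$ letters $a$.
\end{enumerate}
\end{defi}

\noindent\emph{Convention.} The scale $q$ tends to infinity, and all words have a bounded number of letters. Implied constants may depend on $K$ and on these numbers of letters, but never on $q$. Exponents never depend on $K$.

\medskip
An alphabet has $O(q)$ letters. We identify a word $\ba=a_1\cdots a_n$ with the composed map, so that $(h_\zeta\ba)'\asymp q^{-n}$ on $I$ for all $\zeta\in I$. Applying (2) to one letter at a time, we get the following separation property:
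\begin{itemize}
\item[(S)] If $j\leq n$ and $h_\zeta\ba(I)$ meets a given interval of length $O(q^{-j})$, then there are $O(1)$ possibilities for $(a_1,\dots,a_j)$.
\end{itemize}
The transposed letters also form an alphabet, so they satisfy (S) too. In particular $\A^n$ is an alphabet at scale $q^n$.

We now attach alphabets to $\Gamma$. Fix a small compact neighbourhood $\Omega$ of the identity in $G$, stable under inversion and transposition. Fix $0<r<1/4$ such that $n_x\in\Omega$ for $|x|\leq2r$. Fix a symmetric neighbourhood $\Omega_0\subset\Omega$ of the identity whose elements map $[-\frac r4,\frac r4]$ into $[-\frac r2,\frac r2]$. Let $\iota(u)=-1/u$. By co-compactness there is a finite set $\mathcal F\subset G$ with $G=\Gamma\mathcal F\Omega_0$ and $\mathcal F\iota=\mathcal F$.

For $R$ large, let $\A_R$ be the set of triples $(f_a,\gamma_a,f'_a)\in\mathcal F\times\Gamma\times\mathcal F$ such that
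$$a:=f_a^{-1}\gamma_af_a'\in\Omega\,d_R\,\Omega.$$
Note that $|\gamma_a|=R+O(1)$.

\begin{lem}\label{coding}
\begin{enumerate}
\item Transposition is a bijection of $\A_R$, with $\gamma_{a^T}=\gamma_a^{-1}$.
\item $\A_R$ is an alphabet at scale $e^R$, with a constant independent of $R$.
\item For each $M$ there is an injection $a\mapsto(a_1,\dots,a_M)$ from $\A_{MR}$ to $\A_R^M$ such that $a=a_1\cdots a_M$ and $\gamma_a=\gamma_{a_1}\cdots\gamma_{a_M}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $a^T=\iota a^{-1}\iota=(f'_a\iota)^{-1}\gamma_a^{-1}(f_a\iota)$.

(2) The first condition is clear for $\Omega$ small. If $f_a=f_b$ and $|x_a-x_b|\leq e^{-R}$, then $a^{-1}b$ is bounded by \eqref{bruhat}. So $\gamma_a^{-1}\gamma_b$ lies in a fixed finite set. The points $\zeta_a$ are then handled by (1).

(3) Write $a=\omega_0d_{MR}\omega_M^{-1}$ with $\omega_0,\omega_M\in\Omega$. For $0<j<M$ write $f_a\omega_0d_{jR}=g_jf_j\omega_j$, with $g_j\in\Gamma$, $f_j\in\mathcal F$ and $\omega_j\in\Omega_0$. Put $(g_0,f_0)=(1,f_a)$ and $(g_M,f_M)=(\gamma_a,f_a')$. The triple $(f_{j-1},g_{j-1}^{-1}g_j,f_j)$ then gives the letter $a_j=\omega_{j-1}d_R\omega_j^{-1}$.
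\end{proof}

\subsection{The uncertainty principle}
Set $w(a)=\|\rr(\gamma_a)\|$ and $w^*(a)=\|\rr(\gamma_a^{-1})\|$. Both weights are submultiplicative under the factorization of Lemma \ref{coding}. By Proposition \ref{growth}, both satisfy
\begin{equation}\label{weights}
\max_{a\in\A_R}w(a)\lesssim e^{\Lambda R},\qquad\sum_{a\in\A_R}w(a)\lesssim e^{(\delta+\epsilon)R}.
\end{equation}
For $p=(\theta,\zeta,\eta)\in\Pi:=\R\times I\times I$, define a matrix indexed by $\A_R\times\A_R$:
$$T_R^p(a,b):=\sqrt{w(a)w^*(b)}\,\exp\big(ie^\theta h_\zeta(x_a)h_\eta(x_b)\big).$$
Matrix norms are $\ell^2$ operator norms unless otherwise stated. By \eqref{weights}, each row and each column of $T_R^p$ has $\ell^2$ norm $O(e^{(\delta_1+\epsilon)R})$. Theorem \ref{main} will follow from the next statement.

\begin{thm}\label{fup}
For all $K,\epsilon>0$ we have $\|T_R^p\|\lesssim_{K,\epsilon}e^{(\delta_1+\epsilon)R}$, uniformly for $|\theta-R|\leq K$ and $\zeta,\eta\in I$.
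\end{thm}

We will use two elementary facts about matrices.

\begin{lem}\label{schur}
Let $H$ be a smooth function on a neighbourhood of a product of two fixed boxes, with bounded derivatives of all orders. Let $\phi$ and $\psi$ map the row and column indices of a matrix into these boxes. Then multiplying the $(a,b)$ entry by $H(\phi(a),\psi(b))$ increases the norm by at most a bounded factor.
\end{lem}

\begin{proof}
Cut off $H$ and expand it in an absolutely convergent Fourier series. Each term acts by multiplying rows and columns by unimodular numbers.
\end{proof}

\begin{lem}\label{two}
Consider a matrix with rows $(a_1,a_2)$, columns $(b_1,b_2)$ and entries
$$e^{i\phi(a_1,b_2)}A_{b_2}(a_1,b_1)B_{a_1}(a_2,b_2),$$
where $\phi$ is real. Its norm is at most $\sup_{b_2}\|A_{b_2}\|\sup_{a_1}\|B_{a_1}\|$. The same inequality holds for the largest $\ell^2$ norm of a row, and for that of a column.
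\end{lem}

\begin{proof}
The operator is the composition of $\bigoplus_{b_2}A_{b_2}$, a diagonal unitary, and $\bigoplus_{a_1}B_{a_1}$. For a row, sum over $b_1$ and then over $b_2$. For a column, sum over $a_2$ and then over $a_1$.
\end{proof}

\begin{cor}\label{logfup}
For $t$ real and $R=\log|t|$ large, the matrix
$$\mathcal L_t(a,b):=\sqrt{w(a)w(b)}\,(1+x_a\zeta_b)^{-2it},\qquad a,b\in\A_R,$$
has norm $O_\epsilon(|t|^{\delta_1+\epsilon})$.
\end{cor}

\begin{proof}
By complex conjugation we may assume $t<0$. Replacing $b$ by $b^T$ turns $w(b)$ into $w^*(b)$ and $\zeta_b$ into $x_b$. Factor $a=a_1a_2$ and $b=b_2b_1$ with letters in $\A_{R/2}$. It is enough to bound the larger matrix indexed by all pairs of two-letter words, in which the weights are replaced by the products of the weights of the letters.

Set $x=x_{a_1}$, $y=x_{b_2}$, $\sx=\alpha_{a_1}h_{\zeta_{a_1}}(x_{a_2})$ and $\sy=\alpha_{b_2}h_{\zeta_{b_2}}(x_{b_1})$. Then $\sx,\sy=O(|t|^{-1/2})$, and Taylor's formula gives
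$$\log(1+x_ax_b)=\log(1+xy)+h_y(x)\,\sy+h_x(y)\,\sx+|t|^{-1}H,$$
where $H$ is a function of $(x,|t|^{1/2}\sx)$ and $(y,|t|^{1/2}\sy)$ with bounded derivatives. Lemma \ref{schur} lets us drop $H$. What remains is
$$(1+xy)^{-2it}\,T_{R/2}^{p_1}(a_1,b_1)\,T_{R/2}^{p_2}(a_2,b_2),$$
where $p_1=(\log(2|t|\alpha_{b_2}),x_{b_2},\zeta_{b_2})$ and $p_2=(\log(2|t|\alpha_{a_1}),\zeta_{a_1},x_{a_1})$. We conclude by Lemma \ref{two} and Theorem \ref{fup}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $F\neq0$ be an eigenfunction with parameter $s=\sigma+it$, where $\sigma\geq1/2$. The group $G$ acts on smooth $s$-densities on $\R\cup\{\infty\}$ by $g^*\psi=(g')^s\,\psi\circ g$. The densities $P_z(u)=(\operatorname{Im}z/|u-z|^2)^s$ satisfy $g^*P_{gz}=P_z$.

We use the boundary value theorem of Helgason and Lewis \cite{Helgason,Lewis}: if $\Re s>0$, every solution of $\Delta F=s(1-s)F$ on $\Hy$ of at most exponential growth can be written as $F(z)=\D(P_z)$, for a unique continuous linear form $\D$ on smooth $s$-densities. Equivariance and co-compactness give the growth condition, so we obtain a $V$-valued form $\D\neq0$. By uniqueness, $\D(\psi)=\rr(\gamma)\D(\gamma^*\psi)$ for all $\gamma\in\Gamma$. For $f\in\mathcal F$, set $\D_f(\psi)=\D((f^{-1})^*\psi)$.

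\medskip\noindent\emph{The transfer identity.}
Take a partition of unity on $\R$ by translates of a single bump, rescaled to have radius $\frac r4e^{-R}$. Given $f\in\mathcal F$ and a bump with centre $x\in[-2r,2r]$, write $fn_xd_R=\gamma f'\omega$ with $\omega\in\Omega_0$. The triple $(f,\gamma,f')$ gives the letter $a=n_xd_R\omega^{-1}\in\A_R$. The map $a^{-1}$ sends the support of the bump into $[-\frac r2,\frac r2]$, and each letter arises from $O(1)$ bumps.

We obtain functions $\chi_a$ supported in $[-\frac r2,\frac r2]$, uniformly bounded in every $C^m$, such that $\sum_{f_a=f}\chi_a\circ a^{-1}=1$ on $[-r,r]$. Thus for $\psi$ supported in $[-r,r]$ and all large $R$,
\begin{equation}\label{transfer}
\D_f(\psi)=\sum_{a\in\A_R,\ f_a=f}\rr(\gamma_a)\,\D_{f'_a}\big(\chi_a\,(a')^s\,\psi\circ a\big).
\end{equation}
The support of $\D$ is $\Gamma$-invariant and $\Gamma$ acts minimally on the boundary. Hence the left side of \eqref{transfer} does not vanish identically. Letting $R\to\infty$ and using \eqref{weights}, we recover the bound $\sigma\leq\delta$ of \cite{NS}.

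The identity also bounds the order of $\D$ independently of $s$. Fix an integer $k>\delta+1$ and let $\psi$ be supported in $[-\frac r2,\frac r2]$. Convolving with rescaled bumps whose moments of orders $1,\dots,k$ vanish, write $\psi=\sum_{R\geq R_0}\psi_R$. Here $R$ runs over the integers, $\psi_R$ is supported in $[-r,r]$, and $\|\psi_R\|_{C^m}\lesssim_me^{(m-k)R}\|\psi\|_{C^k}$ for all $m$. Then \eqref{transfer} at scale $R$ gives
$$\|\D_f(\psi_R)\|\leq C_\D\,e^{(\delta+1-k)R}\|\psi\|_{C^k},$$
which is summable. So $\D_f$ has order at most $k$ on $[-\frac r2,\frac r2]$.

\medskip\noindent\emph{Reduction to $\mathcal L_t$.}
Assume now that $|t|$ is large, and take $R=\log|t|$. Let $\mathcal H$ be the Sobolev space $H^{k+1}(I)$. For $a\in\A_R$, define an element $E_a$ of the Hilbert space $\mathcal H^*\otimes V$ by
$$E_a(\psi):=\sqrt{w(a)}\;\D_{f'_a}\big(\chi_a(u)(1+\zeta_au)^{-2s}\psi(u)\big).$$
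By \eqref{transfer}, the vector $E=(E_a)_{a\in\A_R}$ is not zero. For complex $|\zeta|\leq1$ and $u\in I$ we have $(1+\zeta a(u))^{-2s}=(1+\zeta x_a)^{-2it}Q_a(\zeta,u)$, where
$$Q_a(\zeta,u)=(1+\zeta a(u))^{-2\sigma}\Big(1+\frac{\zeta\alpha_ah_{\zeta_a}(u)}{1+\zeta x_a}\Big)^{-2it}.$$
This function is holomorphic in $\zeta$. Since $|t|\alpha_a\asymp1$, it is uniformly bounded together with its $u$-derivatives. Hence $Q_a=\sum_{j\geq0}\zeta^jQ_{a,j}(u)$ with $\|Q_{a,j}\|_{C^{k+1}}\lesssim1$. Applying \eqref{transfer} with $f=f'_b$, we get
\begin{equation}\label{fixed}
E_b(\psi)=\sum_{j\geq0}\sum_{f\in\mathcal F}\mathbf 1_{f'_b=f}\;\zeta_b^j\sum_{a\in\A_R}\mathcal L_t(a,b)\,E_{a,j,f}(\chi_b\psi),
\end{equation}
where
$$E_{a,j,f}(\psi):=\mathbf 1_{f_a=f}\;\alpha_a^s\,\frac{\rr(\gamma_a)}{w(a)}\,E_a(Q_{a,j}\cdot\psi\circ a).$$

Composition with $a$ is uniformly bounded on $\mathcal H$. Indeed, each derivative of $\psi$ comes with a factor $O(\alpha_a)$, which beats the factor $\alpha_a^{-1/2}$ from the change of variables, and $\psi$ itself is controlled by its supremum. Therefore $\|E_{a,j,f}\|\lesssim|t|^{-\sigma}\|E_a\|$.

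Multiplication by $\chi_b$ is uniformly bounded on $\mathcal H$, and $|\zeta_b|\leq1/2$. Moreover, a scalar matrix has the same norm on Hilbert-valued sequences as on scalar ones. So \eqref{fixed} and Corollary \ref{logfup} give
$$\|E\|\leq C_\epsilon|t|^{\delta_1+\epsilon-\sigma}\|E\|,$$
with $C_\epsilon$ independent of the eigenfunction. If $\sigma\geq\delta_1+2\epsilon$, this forces $|t|$ to be bounded. Since $\sigma\leq\delta$ and the spectrum is discrete, there are finitely many such eigenvalues. \qed

\section{Chains of matrices}

Let $\A$ be an alphabet at scale $q$. A \emph{family of length $n$} is a map $p\mapsto A^p$ from $\Pi$ to the matrices indexed by $\A^n\times\A^n$. We write $\|A\|=\sup_p\|A^p\|$.

Let $A_1,\dots,A_n$ be families, possibly of different lengths. Their \emph{chain} has row indices $\ba=\ba_1\cdots\ba_n$ and column indices $\bb=\bb_n\cdots\bb_1$; note the reversed order. Given $p=(\theta,\zeta,\eta)$, set
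$$g_i=h_\zeta\ba_1\cdots\ba_{i-1},\qquad k_i=h_\eta\bb_n\cdots\bb_{i+1},$$
$$\sx_i=g_i\ba_i(0)-g_i(0),\qquad\sy_i=k_i\bb_i(0)-k_i(0),$$
$$p_i=(\theta_i,\zeta_i,\eta_i):=\big(\theta+\log\alpha_{g_i}+\log\alpha_{k_i},\ \zeta_{g_i},\ \zeta_{k_i}\big)\in\Pi.$$
We then define
$$(A_1\star\dots\star A_n)^p(\ba,\bb):=\exp\Big(ie^\theta\sum_{i<j}\sx_i\sy_j\Big)\prod_{i=1}^nA_i^{p_i}(\ba_i,\bb_i).$$

The parameter $p_i$ depends only on $p$, on the row letters of earlier factors, and on the column letters of later factors. It is an $O(1)$-Lipschitz function of $p$. By \eqref{bruhat},
\begin{equation}\label{sums}
\sum_i\sx_i=h_\zeta(x_\ba),\quad\sum_i\sy_i=h_\eta(x_\bb),\quad e^\theta\sx_i\sy_i=e^{\theta_i}h_{\zeta_i}(x_{\ba_i})h_{\eta_i}(x_{\bb_i}).
\end{equation}
The same formula \eqref{bruhat} shows that grouping consecutive factors does not change the chain, so $\star$ is associative. It is also multilinear. Lemma \ref{two} and induction give
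\begin{equation}\label{submult}
\|A_1\star\dots\star A_n\|\leq\|A_1\|\cdots\|A_n\|,
\end{equation}
and likewise for the largest row norm and the largest column norm. When all the factors have length one, we have
\begin{equation}\label{sizes}
|\sx_i|\lesssim q^{1-i},\qquad|\sy_j|\lesssim q^{j-n}.
\end{equation}

\begin{defi}
A family $A$ of length one is \emph{$(\nu,\kappa)$-admissible}, with constant $K$, if:
\begin{itemize}
\item[(A1)] $A^p=0$ for $|\theta-\log q|\geq K$, and each entry is $Kq$-Lipschitz in $p$;
\item[(A2)] $\|A\|\leq K$, and each row and column of each $A^p$ has $\ell^2$ norm at most $Kq^{-\nu}$;
\item[(A3)] $\sum_{a,b}\sup_p|A^p(a,b)|^2\leq Kq^\kappa$.
\end{itemize}
\end{defi}

The next lemma is the source of all the cancellation.

\begin{lem}[Fourth moment]\label{fourth}
Let $U$ be $(\nu,\kappa)$-admissible, and assume that $|\partial_\theta^jU^p(a,b)|\lesssim_jq^{3j}$ for all $j$. Let $W=U^{\star n}$. Then for all $\zeta,\eta\in I$,
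$$\int_\R\tr\big((W^{p*}W^p)^2\big)\,d\theta\lesssim q^{(\kappa-2\nu)n+5}.$$
\end{lem}

\begin{proof}
The trace is the sum over $\ba,\ba',\bb,\bb'$ of
$$W^p(\ba,\bb)\,\overline{W^p(\ba',\bb)}\,W^p(\ba',\bb')\,\overline{W^p(\ba,\bb')}.$$
Each term is $e^{ie^\theta\Psi}$ times an amplitude, where $\Psi$ does not depend on $\theta$. The amplitude is supported where $\theta=n\log q+O(1)$, and its $j$-th derivative in $\theta$ is $O(q^{3j})$. Put $x=h_\zeta(x_\ba)$ and $y=h_\eta(x_\bb)$, and define $x',y'$ similarly. By \eqref{sums} and \eqref{sizes},
$$\Psi=(x-x')(y-y')+O(q^{1-n}).$$
If $|\Psi|\geq q^{4-n}$, each integration by parts in $\theta$ gains a factor $q^{-1}$. So these terms contribute $O(q^{-m})$ for every $m$.

The remaining terms satisfy $|x-x'||y-y'|\leq Cq^{4-n}$. This condition is symmetric in $\ba$ and $\ba'$. By the inequality $2|uv|\leq|u|^2+|v|^2$, it therefore suffices to bound, for each $p$, the sum of $|W^p(\ba,\bb)|^2|W^p(\ba',\bb')|^2$ over these terms.

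Fix $(\ba,\bb)$, and let $i$ be the largest integer in $[0,n]$ with $|x-x'|\leq2q^{-i}$. If $i<n$, then $|y-y'|\lesssim q^{-(n-i-5)}$. For each value of $i$, property (S) leaves $O(1)$ choices for $(a_1',\dots,a_i')$ and $O(q^5)$ choices for $(b'_{i+1},\dots,b'_n)$. Once these are fixed, the numbers $|W^p(\ba',\bb')|$ are the moduli of the entries of the tensor product of one row of $U^{\star i}$ and one column of $U^{\star(n-i)}$. So their squares sum to $O(q^{-2\nu n})$. Finally, $\sum_{\ba,\bb}|W^p(\ba,\bb)|^2\lesssim q^{\kappa n}$ by (A3).
\end{proof}

To exploit an average over $\theta$ we need the following equidistribution property, which is proved in the Appendix. Call a measure on $\A$ \emph{$\nu$-diffuse} if its total mass is at most $1$ and each letter has mass at most $q^{-\nu}$.

\begin{propo}\label{equi}
Let $0<\nu\leq1$. There exist $B=B(\nu)>0$ and, for each integer $D\geq1$, an integer $N=N(\nu,D)$, with the following property. Let $\Pb$ be a product of $N$ measures on $\A$, each of them $\nu$-diffuse. Then for all $\zeta,u\in I$ and every interval $J$ of length $q^{-D}$,
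$$\Pb\big\{\ba\in\A^N\ :\ \log(h_\zeta\ba)'(u)\in J\big\}\lesssim q^{B-D}.$$
\end{propo}

\section{Decay of chains and the uncertainty principle}

The main result of this section says that a long enough chain of bounded matrices with small rows and columns has small norm. It is essential that the required length does not depend on $K$.

\begin{thm}\label{chain}
For each $0<\nu\leq1$ there is an integer $M=M(\nu)$ such that every family $A$ satisfying \textup{(A1)} and \textup{(A2)} obeys $\|A^{\star M}\|\lesssim q^{-\nu/2}$.
\end{thm}

\subsection{Proof of Theorem \ref{fup}}
Let us first show how Theorem \ref{chain} implies the uncertainty principle. Set
$$\beta_*:=\sup_K\ \limsup_{R\to\infty}\ \frac1R\log\sup_{|\theta-R|\leq K}\|T_R^p\|,$$
where the inner supremum also runs over $\zeta,\eta\in I$. The Hilbert--Schmidt norm shows that $\beta_*\leq\delta$. Assume that $\beta_*>\delta_1$, and put
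$$\nu=\min(1,\beta_*-\delta_1),\qquad M=M(\nu),\qquad\epsilon=\frac{\nu}{4M}.$$

Fix $K$ and let $q=e^R$. If $|\theta-MR|\leq K$, then the parameters $p_i$ of a chain of $M$ letters from $\A_R$ satisfy $|\theta_i-R|\leq K'$, for some $K'$ independent of $R$. Choose $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-K',K']$, and set
$$A^p:=\chi(\theta-R)\,q^{-\beta_*-\epsilon}\,T_R^p.$$
By the definition of $\beta_*$ and by \eqref{weights}, this family satisfies (A1) and (A2), with a constant independent of $R$.

Let $|\theta-MR|\leq K$. By Lemma \ref{coding}(3) and \eqref{sums}, the matrix $T^p_{MR}$ is obtained from
$$q^{M(\beta_*+\epsilon)}(A^{\star M})^p(\ba,\bb)\prod_{j<i}\exp(ie^\theta\sx_i\sy_j)$$
by deleting some rows and columns and multiplying the others by numbers in $[0,1]$. For $j<i$, \eqref{sizes} shows that $e^\theta\sx_i\sy_j$ is the product of a bounded function of $\ba$ and a bounded function of $\bb$. Lemma \ref{schur} and Theorem \ref{chain} therefore give
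$$\|T_{MR}^p\|\lesssim q^{M(\beta_*+\epsilon)-\nu/2}=e^{(\beta_*-\epsilon)MR}.$$
Since $\epsilon$ does not depend on $K$, we get $\beta_*\leq\beta_*-\epsilon$, a contradiction. \qed

\subsection{Proof of Theorem \ref{chain}}
We iterate the following statement.

\begin{propo}\label{decrement}
For each $0<\nu\leq1$ there exist an integer $M_1$ and $c_0>0$, depending only on $\nu$, with the following property. Let $A$ be $(\nu,\kappa)$-admissible, with $-1\leq\kappa\leq2$. Then there is a $(\nu,\kappa-c_0)$-admissible family $Z$ over the alphabet $\A^{M_1}$, at scale $q^{M_1}$, such that
$$\|A^{\star M_1}-Z\|\lesssim q^{-\nu/2}.$$
The constant of $Z$ depends only on $K$ and $\nu$.
\end{propo}

To see that this suffices, note that a family satisfying (A1) and (A2) is $(\nu,2)$-admissible. Let $j$ be the first integer with $2-jc_0<-1$, and apply the proposition $j$ times. By associativity, multilinearity and \eqref{submult}, the chain $A^{\star M_1^j}$ is within $O(q^{-\nu/2})$ of a family satisfying (A3) with a negative exponent $\kappa<-1$. That family has Hilbert--Schmidt norm $O(q^{-1/2})$, and Theorem \ref{chain} follows.

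\begin{proof}[Proof of Proposition \ref{decrement}]
With $B(\nu)$ and $N(\nu,D)$ as in Proposition \ref{equi}, set
$$n=\Big\lceil\frac{B+7}\nu\Big\rceil,\quad D=10n,\quad N=N(\nu,D),\quad l=N+2D+n,\quad L=\Big\lceil\frac{60}\nu\Big\rceil.$$
We will take $M_1=Ll$ and $c_0=\nu n/(2l)$.

\medskip\noindent\emph{Step 1: a diffuse majorant.}
Let $m(a,b)=\sup_p|A^p(a,b)|^2$ and $m(b)=\sum_am(a,b)$. Call $(a,b)$ \emph{heavy} if $m(a,b)>q^{-\nu}m(b)$. Each column contains at most $q^\nu$ heavy pairs. Let $A_0^p$ be the part of $A^p$ carried by the heavy pairs. The Cauchy--Schwarz inequality in each row gives
$$\|A_0^pv\|^2\leq K^2q^{-2\nu}\sum_{(a,b)\text{ heavy}}|v(b)|^2\leq K^2q^{-\nu}\|v\|^2.$$

Let $U$ be the convolution in $\theta$ of $A-A_0$ with a smooth probability density of width $q^{-3}$. The convolution changes each entry by $O(q^{-2})$, hence the norm by $O(q^{-1})$. So $\|A-U\|\lesssim q^{-\nu/2}$, and $U$ satisfies the hypotheses of Lemma \ref{fourth}. Moreover
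\begin{equation}\label{majorant}
|U^p(a,b)|^2\leq m(b)\mu_b(a),\qquad\sum_bm(b)\lesssim q^\kappa,
\end{equation}
where each $\mu_b$ is a $\nu$-diffuse measure which does not depend on $p$.

\medskip\noindent\emph{Step 2: discarding the small singular values.}
Let $W=U^{\star n}$, and for each $p$ set
$$\widetilde W:=W\,W^*W(W^*W+q^{-2})^{-1}=WW^*(WW^*+q^{-2})^{-1}\,W.$$
A singular value $\tau$ of $W$ becomes $\tau^3/(\tau^2+q^{-2})$. This is within $q^{-1}$ of $\tau$, and is at most $q\tau^2$. Hence $\|W-\widetilde W\|\leq q^{-1}$, and Lemma \ref{fourth} gives
\begin{equation}\label{average}
\int_\R\|\widetilde W^p\|_{HS}^2\,d\theta\lesssim q^{(\kappa-2\nu)n+7}\qquad\text{for all }\zeta,\eta\in I.
\end{equation}

We can obtain $\widetilde W$ from $W$ by multiplying by a contraction on either side. So $\|\widetilde W\|\lesssim1$, and its rows and columns have norm $O(q^{-\nu n})$. The entries of $W$ are $O(q^n)$-Lipschitz in $p$, so $W$ is $O(q^{2n})$-Lipschitz in norm. By the resolvent identity, $\widetilde W$ is $O(q^{2n+2})$-Lipschitz in norm, and in particular $O(q^{3n})$-Lipschitz.

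\medskip\noindent\emph{Step 3: randomizing the dilation.}
Consider the family of length $l$ given by
$$Y:=U^{\star N}\star U^{\star D}\star\widetilde W\star U^{\star D}.$$
For a constant $C_1$, let $\overline Y{}^p(\ba,\bb)$ be the supremum of $|Y^{p'}(\ba,\bb)|$ over $|p'-p|\leq C_1q^{-D}$. We claim that there is a function $m_Y$, independent of $p$, such that
\begin{equation}\label{columns}
\sum_\ba\overline Y{}^p(\ba,\bb)^2\leq m_Y(\bb)\quad\text{for all }p,\qquad\sum_\bb m_Y(\bb)\lesssim q^{\kappa l-\nu n}.
\end{equation}

Write $\ba=\ba_1\ba_2\ba_3\ba_4$ and $\bb=\bb_4\bb_3\bb_2\bb_1$ according to the four factors. Extend $m(b)$ and $\mu_b$ to words by taking products. The maps $\ba_2^T$ and $\bb_4^T$ contract $I$ by a factor $O(q^{-D})$. So, for all the $p'$ above, $\widetilde W$ is evaluated within $O(q^{-D})$ of the point
$$(\Theta+\theta',\ \zeta_{\ba_2},\ \zeta_{\bb_4}),\qquad\text{where }\Theta=\log(h_\zeta\ba_1)'(x_{\ba_2}),$$
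and where $\theta'$ depends only on $p$, $\ba_2$ and $\bb_4$. Define
$$\Phi(\theta)=\Phi(\theta;\ba_2,\bb_3,\bb_4):=\sum_{\ba_3}\big|\widetilde W^{(\theta,\zeta_{\ba_2},\zeta_{\bb_4})}(\ba_3,\bb_3)\big|^2.$$
Moving the parameter by $O(q^{-D})$ changes each entry of $\widetilde W$ by $O(q^{-7n})$. Using \eqref{majorant} for the other three factors, we find
$$\sum_{\ba_3,\ba_4}\overline Y{}^p(\ba,\bb)^2\lesssim m(\bb_1)m(\bb_2)m(\bb_4)\,\mu_{\bb_1}(\ba_1)\mu_{\bb_2}(\ba_2)\big(\Phi(\Theta+\theta')+q^{-13n}\big).$$
For the same reason, on any interval $J$ of length $q^{-D}$ we have $\sup_J\Phi\lesssim q^D\int_J\Phi+q^{-13n}$. Proposition \ref{equi} then gives
$$\sum_{\ba_1}\mu_{\bb_1}(\ba_1)\,\Phi(\Theta+\theta')\lesssim q^B\int_\R\Phi(\theta)\,d\theta+q^{-13n}.$$
The right side no longer depends on $p$. So the first part of \eqref{columns} holds with
$$m_Y(\bb):=C\,m(\bb_1)m(\bb_2)m(\bb_4)\sum_{\ba_2}\mu_{\bb_2}(\ba_2)\Big(q^B\int_\R\Phi\,d\theta+q^{-13n}\Big).$$
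By \eqref{average}, the sum of the last bracket over $\bb_3$ is
$$\lesssim q^{B+7+(\kappa-2\nu)n}+q^{-12n}\lesssim q^{(\kappa-\nu)n}.$$
The other $l-n$ column letters contribute $O(q^{\kappa(l-n)})$. This proves \eqref{columns}.

\medskip\noindent\emph{Step 4: conclusion.}
Let $Z=Y^{\star L}$. By Steps 1 and 2 and by \eqref{submult}, we have $\|A^{\star M_1}-Z\|\lesssim q^{-\nu/2}$, and $Z$ satisfies (A2) at scale $q^{M_1}$. It vanishes unless $\theta=M_1\log q+O(1)$. Its entries are $O(q^{M_1}+q^{3n})$-Lipschitz and $3n\leq M_1$, so (A1) holds as well.

To check (A3), choose a $q^{-D}$-dense subset $\mathcal N$ of the support of $Z$ with $O(q^{3D})$ points. The parameters $p_j$ of the $L$ factors are $O(1)$-Lipschitz in $p$. So for a suitable $C_1$,
$$\sup_p|Z^p(\ba,\bb)|^2\leq\sum_{p\in\mathcal N}\prod_{j=1}^L\overline Y{}^{p_j}(\ba_j,\bb_j)^2,$$
where $\ba_j,\bb_j$ now denote the indices of the $j$-th copy of $Y$. For fixed $p$ and $\bb$, the parameter $p_j$ depends only on $\ba_1,\dots,\ba_{j-1}$. We may therefore sum over $\ba_L,\dots,\ba_1$ in this order, using \eqref{columns} each time, and then sum over $\bb$. Since $3D\leq L\nu n/2$, we obtain
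$$\sum_{\ba,\bb}\sup_p|Z^p(\ba,\bb)|^2\lesssim q^{3D+L(\kappa l-\nu n)}\leq(q^{M_1})^{\kappa-c_0}.\qedhere$$
\end{proof}

\section{Final remarks}

We end with some questions that this paper leaves open.

\begin{itemize}
\item We do not determine $\sigma_{\rm ess}$ in general. For representations of Teichm\"uller type, a natural candidate is the exponent $\delta_0\leq\delta_1$ of \cite{NS}. Our bound for $\|\mathcal L_t\|$ already has the size of the bound for a single row. To go further one would have to find cancellation in the powers of the operator in \eqref{fixed}.
\item The exponent $\delta_1$ is explicit, but we have no useful bound on the number of exceptional eigenvalues. How does this number grow in a tower of covers?
\item On hyperbolic manifolds of higher dimension, the product $(x-x')(y-y')$ in Lemma \ref{fourth} becomes a scalar product, which can vanish by orthogonality. Does the bound $(\delta+\Lambda)/2$ survive?
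\end{itemize}

\appendix

\section{Derivatives of random words}

We prove Proposition \ref{equi}. The input is Bourgain's exponential sum estimate \cite{Bourgain}, in the form given in \cite[Proposition 3.2]{BD1}. See \cite{OSS} for a sharper version.

\begin{thm}\label{bourgain}
For each $\nu'>0$ there exist an integer $m$ and $\varepsilon>0$ with the following property. Let $C_0\geq1$ and $|\tau|\geq1$, and let $\lambda_1,\dots,\lambda_m$ be measures of mass at most $1$ on $[C_0^{-1},C_0]$. Assume that for all $i$ and all $r\in[|\tau|^{-1},|\tau|^{-\varepsilon}]$,
$$(\lambda_i\times\lambda_i)\{|t-\tilde t|\leq r\}\leq C_0r^{\nu'}.$$
Then
$$\Big|\int e^{i\tau t_1\cdots t_m}\,d\lambda_1(t_1)\cdots d\lambda_m(t_m)\Big|\leq C(C_0,\nu')\,|\tau|^{-\varepsilon}.$$
\end{thm}

Below, $\Pb$ and $\E$ refer to a product of $\nu$-diffuse measures, and a tilde denotes an independent copy. All masses are at most $1$, so the usual inequalities of Markov and H\"older apply. If $\bw$ has $k$ letters, $u\in I$, and $J$ is an interval with $q^{-k}\leq|J|\leq1$, then (S) gives
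\begin{equation}\label{frostman}
\Pb\{\bw(u)\in J\}+\Pb\{\bw^T(u)\in J\}\lesssim(q|J|)^\nu.
\end{equation}
Take $m$ and $\varepsilon$ from Theorem \ref{bourgain} with $\nu'=\nu/4$, and set
$$j=\lceil9/\varepsilon\rceil,\qquad j'=j+4,\qquad B=(2m+2)j'.$$

\begin{lem}\label{decay}
Let $\ba$ have $D$ letters, let $\zeta,u\in I$, and put $\Theta=\log(h_\zeta\ba)'(u)$. If $q^B\leq|\xi|\leq q^D$, then $|\E\,e^{i\xi\Theta}|\lesssim q^{-\nu/4}$.
\end{lem}

\begin{proof}
Define the integer $k$ by $q^{k+j+2}\leq|\xi|<q^{k+j+3}$. Then $(2m+1)j'\leq k\leq D-2$. Write $\ba=a\bw b\mathbf c$, where $a,b$ are letters and $\bw$ has $k$ letters, and fix $\mathbf c$. Put $v=a^T(\zeta)$ and $z=b\mathbf c(u)$.

For fixed $\bw$, the variable $\Theta$ equals $-2\log(1+v\bw(z))$, plus a function of $a$, plus a function of $b$. Two applications of the Cauchy--Schwarz inequality, followed by H\"older's inequality in $\bw$, give
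$$|\E\,e^{i\xi\Theta}|^4\leq\E_{a,\tilde a,b,\tilde b}\,\big|\E_\bw\,e^{-2i\xi\Psi}\big|,$$
where, with $x=\bw(z)$ and $\tilde x=\bw(\tilde z)$,
$$\Psi=\log\Big(1+\frac{(v-\tilde v)(x-\tilde x)}{(1+v\tilde x)(1+\tilde vx)}\Big).$$
Outside a set of measure $O(q^{-\nu})$ we have $|v-\tilde v|\geq1/q$ and $|z-\tilde z|\geq1/q$. Fix such $a,\tilde a,b,\tilde b$.

Write $\bw=\bg_0\bw_1\bg_1\cdots\bw_m\bg_m$, where $\bg_m$ has at least $j'$ letters and the other words have exactly $j'$. By the mean value theorem,
$$x-\tilde x=(\bg_m(z)-\bg_m(\tilde z))\prod_{i=1}^m(\bg_{i-1}\bw_i)'(u_i)\qquad\text{for some }u_i\in\bg_i(I).$$
We replace each $u_i$ by $x_{\bg_i}$, replace $x$ and $\tilde x$ by $x_{\bg_0}$ in the denominator, and linearize the logarithm. These changes cause a relative error $O(q^{-j'})$. Since $|\xi\Psi|\lesssim q^{j+3}$, we get
$$-2\xi\Psi=\tau\,t_1\cdots t_m+O(q^{-1}),\qquad t_i:=q^{2j'}(\bg_{i-1}\bw_i)'(x_{\bg_i})\asymp1.$$
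Here $\tau$ does not depend on $\bw_1,\dots,\bw_m$, and $q^j\lesssim|\tau|\lesssim q^{j+3}$. Once the words $\bg_i$ are fixed, the variables $t_i$ are independent.

We now check non-concentration. Let $\tilde t_i$ correspond to an independent copy $\tilde\bw_i$, and put $y=\bw_i(x_{\bg_i})$ and $\tilde y=\tilde\bw_i(x_{\bg_i})$. The difference $\log t_i-\log\tilde t_i$ depends on $\bg_{i-1}$ only through the term
$$-2\log(1+\zeta'y)+2\log(1+\zeta'\tilde y),\qquad\zeta'=\zeta_{\bg_{i-1}}.$$
This term is monotone in $\zeta'\in I$, with derivative of size $\asymp|y-\tilde y|$. So if $|t_i-\tilde t_i|\leq r$, then either $|y-\tilde y|\leq\sqrt r$, or $\zeta'$ lies in an interval of length $O(\sqrt r)$ determined by $\bw_i$, $\tilde\bw_i$ and $\bg_i$. For $q^{-2j'}\leq r\leq q^{-8}$, \eqref{frostman} gives
$$\Pb\{|t_i-\tilde t_i|\leq r\}\lesssim(q\sqrt r)^\nu\leq r^{3\nu/8}.$$

Apply Markov's inequality and sum over dyadic $r$ in this range. Outside a set of $(\bg_0,\dots,\bg_m)$ of measure $O(q^{-\nu})$, the conditional measure of $\{|t_i-\tilde t_i|\leq r\}$ is at most $r^{\nu/4}$, for all $i$ and all these $r$. For $q$ large we have $[|\tau|^{-1},|\tau|^{-\varepsilon}]\subset[q^{-2j'},\frac12q^{-8}]$. So for the remaining $(\bg_0,\dots,\bg_m)$, Theorem \ref{bourgain} bounds the average of $e^{i\tau t_1\cdots t_m}$ by $O(q^{-9})$. Altogether $|\E\,e^{i\xi\Theta}|^4\lesssim q^{-\nu}$.
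\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}]
We may assume that $D>B$. Let $n=\lceil4D/\nu\rceil$ and $N=3Dn$. Write $\ba=\ba_1\bg_1\cdots\ba_n\bg_n$, where each $\ba_i$ has $D$ letters and each $\bg_i$ has $2D$ letters. Fix the words $\bg_i$ and put $\bg_0=h_\zeta$. By the chain rule and \eqref{bruhat},
$$\Theta:=\log(h_\zeta\ba)'(u)=\mathrm{const}+\sum_{i=1}^n\log(h_{\zeta_{\bg_{i-1}}}\ba_i)'(x_{\bg_i})+O(q^{-2D}).$$
The terms of the sum are independent. For $q^B\leq|\xi|\leq q^D$, Lemma \ref{decay} therefore gives
$$|\E\,e^{i\xi\Theta}|\lesssim q^{-n\nu/4}+q^{-D}\lesssim q^{-D}.$$
Majorizing the indicator function of $J$ by a multiple of a Fej\'er kernel, we conclude that
$$\Pb\{\Theta\in J\}\lesssim q^{-D}\int_{|\xi|\leq q^D}|\E\,e^{i\xi\Theta}|\,d\xi\lesssim q^{B-D}.\qedhere$$
\end{proof}

\end{document}
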